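\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\Proof}{\smallskip\noindent{\bf Proof: }}
\newcommand{\Remark}{\smallskip\noindent{\bf Remark: }}
\newcommand{\qed}{\hfill$\square$\smallskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Elliptic Islands for Hard Discs in a Convex Container}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext{AMS subject classification: 37C83, 37J40, 82C05}

\begin{abstract}
We study the gas of $N$ equal hard discs in a smooth strictly convex planar container, near a family of periodic orbits on which the discs follow one another along a polygon.

We prove that, for each $N\ge2$, there is a $C^2$-open and $C^\infty$-dense set of containers in which the gas has an elliptic island for every sufficiently small diameter of the discs.

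Hence, in a generic convex container, the Boltzmann--Sinai ergodic hypothesis fails for every number of small discs.

The proof combines Lazutkin coordinates, a controllability argument, the Birkhoff normal form and the KAM theorem.
\end{abstract}

\section{Introduction}

A \emph{container} is a bounded convex plane region $\Omega$ whose boundary is a $C^\infty$ curve of positive curvature. The hard disc gas in $\Omega$ consists of $N$ discs of unit mass and diameter $\eps$, which move freely and collide elastically with each other and with the wall. The centres move in the \emph{table} $\Omega^\eps$ of points at distance at least $\eps/2$ from the wall. The flow preserves the Liouville measure on each level of the energy, and all positive levels are equivalent under a change of the unit of time.

The Boltzmann--Sinai hypothesis says that a gas of hard balls is ergodic once the trivial integrals are fixed. On a flat torus this is the outcome of a program begun by Sinai \cite{sinai} and completed by Sim\'anyi \cite{sim2}. Ergodicity is also known for two balls in a box \cite{sim1} and for any number of balls in some specially built containers \cite{blps,bun2}.

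Much less is known when the wall is focusing. A single disc is not ergodic, by Lazutkin's theorem \cite{laz}, but the caustics are not preserved by collisions between discs, and these collisions are dispersing. The role of the shape of the container was raised by Bunimovich \cite{bun1} and studied numerically by Lansel, Porter and Bunimovich \cite{lpb}. In a circle the angular momentum is conserved, but a general container has no such integral. Nor can one keep the discs apart by placing them on different stable orbits, because any two periodic trajectories of a convex plane billiard meet. (The normals at the vertices of a periodic trajectory lie in no open half-circle, and this cannot hold for two disjoint arcs of the boundary.)

Non-ergodicity has been proved for smooth interactions, by Donnay \cite{don} for two particles and by Rom-Kedar and Turaev \cite{rt} for $N$ particles of high energy. The latter work is the closest to ours. There the particles follow one elliptic orbit of the billiard, which is assumed to exist, and the smooth potential locks their phases, so that they never collide. As its authors point out, the same motions are unstable for hard balls, since a small difference of speeds leads to collisions. To our knowledge, it was not known whether small hard discs are ergodic in a typical convex container, even for $N=2$.

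Here we show that they are not. For each $N\ge2$ there is a $C^2$-open and $C^\infty$-dense set of containers in which the gas has a non-degenerate elliptic periodic orbit for all small $\eps$ (Theorem~\ref{th:1}). In a generic container this holds for every $N$ (Theorem~\ref{th:2}).

As in \cite{rt}, we put all the discs on one elliptic orbit, but we let them collide, with a relative speed of order $\eps$. Such a collision acts like a lens of finite strength, and as $\eps\to0$ the return map is approximated by an explicit polynomial map. Its coefficients can be adjusted by arbitrarily small changes of the wall, and we adjust them so that the collisions themselves lock the phases.

\section{Train orbits: existence and return map}

By a \emph{polygon} we mean a periodic trajectory of the point billiard which is a simple closed curve with obtuse interior angles, run counterclockwise. Let $L$ be its length and $X\in\R$ the arc length along it, with $X=0$ inside a side. A nearby ray is described by its displacement $y$ to the left and its slope $u$. To first order, a flight of length $d$, and a reflection at a point of curvature $\kappa$ with angle $\theta$ to the tangent, act on $(y,u)$ by
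\begin{equation}\label{eq:optics}
F(d)=\begin{pmatrix}1&d\\0&1\end{pmatrix},\qquad
-\begin{pmatrix}1&0\\-2\kappa/\sin\theta&1\end{pmatrix}.
\end{equation}
Let $\Phi(X)$ be the product of these matrices from $0$ to $X$ and let $R=\Phi(L)$, so that $\Phi(X+L)=\Phi(X)R$. We write $\rho(\alpha)$ for the rotation matrix of angle $\alpha$.

In this section we fix the following data:
\begin{itemize}
\item a container and a polygon with $R=\Gamma^{-1}\rho(\alpha)\Gamma$, where $\Gamma\in SL_2(\R)$ and $\alpha/\pi$ is irrational;
\item a multiple $M$ of $N$, the number $\nu=M(N-1)$ and the \emph{marked points} $X_n=nL/\nu$, $1\le n\le\nu$;
\item a number $p>0$ such that the marked points are at distance greater than $5/p$ from the vertices;
\item a number $\sigma>0$ and an angle $\psi$.
\end{itemize}
To each $n$ we attach integers $b,c,m,e$ by
$$n=b+eN=c+m(N-1),\qquad 1\le b\le N,\quad 1\le c\le N-1 .$$

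Since $1$ is not an eigenvalue of $R$, the polygon persists under $C^2$-small changes of the table, and $L$, $X_n$, $\Phi(X_n)$ vary continuously. When we speak of the gas, these symbols refer to the polygon of the table in which the centres move.

\subsection{The periodic orbits}

Let $x_j(t)$, $j\in\Z$, be the positions of the discs along the polygon. The labels $j$ and $j+N$ denote the same disc, and $x_{j+N}=x_j+L$. On a \emph{train orbit} one disc has speed $1+w$ and the others have speed $1$. At the $n$-th collision the fast disc $n$ hits the disc $n+1$ head on, and they exchange their speeds.

\begin{proposition}\label{pr:train}
Let $k,k_1,\dots,k_{N-1}$ be integers depending on $\eps$, with $p\eps k\to1$ and $k_c/k\to(c-\frac12)/(N-1)$ as $\eps\to0$. For small $\eps$ there is a periodic train orbit whose $n$-th collision occurs at
$$x_n=Z_n:=(k_c+mk)L+X_n,\qquad 1\le n\le\nu .$$
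Its speed $w$, its period $T$ and its collision times $t_n$ satisfy
$$w/\eps\to p,\qquad p\eps T/(ML)\to1,\qquad t_n/T\to(n-\tfrac12)/\nu .$$
\end{proposition}

\Proof
Extend $Z_n$ to all $n\in\Z$ by $Z_{n+N-1}=Z_n+(k+1/M)L$, and put
$$\frac TM=\Big(k-1+\frac1M\Big)L+\eps,\qquad w=\frac{L-N\eps}{T/M},\qquad
t_{n+1}-t_n=\frac{Z_{n+1}-Z_n-\eps}{1+w}.$$
Then $t_{n+N-1}-t_n=T/M$. Let the disc $n$ pass through $Z_n$ at time $t_n$, with speed $1+w$ on $[t_{n-1},t_n]$ and speed $1$ on $[t_n,t_{n+N-1}]$. These pieces fit together, because $Z_n+L+T/M=Z_{n+N-1}+\eps$. Since $N$ divides $\nu$, the motion is periodic:
\begin{equation}\label{eq:period}
x_j(t+T)=x_j(t)+(kM+1-\nu/N)L .
\end{equation}

We choose the origin of time by $x_1(0)=X_*$. Then $x_{c+1}(0)$ is within $o(1)$ of $X_*+(c-\frac12)L/(N-1)$, and we fix $X_*$ so that neither $X_*$ nor any of these points is a vertex. The three limits follow.

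It remains to exclude other contacts. At any time, two discs are either at a distance bounded away from zero, or they are a pair $n,n+1$ with $x_{n+1}-x_n=\eps+w|t-t_n|$. For $|t-t_n|\le4/p$ this pair is on one side of the polygon. Otherwise the gap exceeds $3\eps$, so the Euclidean distance exceeds $3\eps/\sqrt2>2\eps$, the angles being obtuse.
\qed

\subsection{The return map}

Suppose that on the train orbit a disc is at $X$ with speed $v$. In Cartesian coordinates along and across the side, we write a nearby position and velocity as
$$\big(X+\eps\sigma\xi,\ \eps^{3/2}\tilde y\big),\qquad
\big(v+\eps^2\Lambda\eta/\sigma,\ \eps^{3/2}\tilde u\big),\qquad
\Lambda=\frac{p\sigma^2}{ML},$$
and we put $\zeta=\Lambda^{-1/2}\,\Gamma\,\Phi(X)^{-1}\binom{\tilde y}{\tilde u}$. Up to the constant factor $\eps^3\Lambda$, the symplectic form is $d\xi\wedge d\eta+d\zeta^1\wedge d\zeta^2$.

The vector $\zeta_j$ belongs to the disc $j$. The longitudinal variables are instead handed over with the speed. Thus $(\xi_0,\eta_0)$ belongs to whichever disc is fast, while $(\xi_c,\eta_c)$ belongs to the disc $n+1$ before the $n$-th collision and to the disc $n$ after it. States just before and just after this collision are extrapolated by free motion to the time $t_n$. We write $\varphi_H^t$ for the flow of a Hamiltonian $H$.

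The next lemma is a computation, which we leave to the appendix.

\begin{lemma}\label{le:limit}
The following hold up to errors which tend to zero with $\eps$, in $C^4$ on compact sets.
\begin{enumerate}
\item A flight of duration $t=O(1/\eps)$ between two points bounded away from the vertices acts by $(\xi,\eta,\zeta)\mapsto(\xi+t\eta/T,\eta,\zeta)$. During the flight the centre stays within $o(\eps)$ of the point of the polygon with coordinate $x_j+\eps\sigma\xi$, where $\xi$ varies affinely in time.
\item If $s_c=\xi_c-\xi_0$ satisfies $\sigma|s_c|<1$, the $n$-th collision occurs at the time $t_n+\sigma s_c/p$ and acts as the time-one map of
$$-\frac p2\Big[\big(1,\ \sigma s_c/p\big)\,\Phi(Z_n)\Gamma^{-1}(\zeta_{n+1}-\zeta_n)\Big]^2 .$$
\end{enumerate}
\end{lemma}

This leads to a model map on $\R^{4N-2}$, with canonical coordinates $s,\eta\in\R^{N-1}$ and $\zeta=(\zeta_1,\dots,\zeta_N)\in(\R^2)^N$. Put
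$$\delta_b\zeta=\zeta_{b+1}-\zeta_b\quad(b<N),\qquad \delta_N\zeta=\rho(-\alpha)\zeta_1-\zeta_N,$$
$$K=\frac12\sum_c\eta_c^2+\frac12\Big(\sum_c\eta_c\Big)^2,\qquad \Theta=M\psi+(1-\nu/N)\alpha,$$
\begin{equation}\label{eq:kick}
h_n=-\frac p2\Big[\big(1,\ \sigma s_c/p\big)\,\Phi(X_n)\Gamma^{-1}\rho(m\psi-e\alpha)\,\delta_b\zeta\Big]^2,
\end{equation}
\begin{equation}\label{eq:Pi}
\Pi=\varphi_K^{1/(2\nu)}\circ\varphi_{h_\nu}^1\circ\varphi_K^{1/\nu}\circ\cdots\circ\varphi_K^{1/\nu}\circ\varphi_{h_1}^1\circ\varphi_K^{1/(2\nu)} .
\end{equation}
The model map $P$ is $\Pi$ followed by the rotation $\rho(\Theta)$ of every $\zeta_j$. We call a point \emph{admissible} if $\sigma|s_c|<1$ for all $c$ along the flows that make up its image under $\Pi$.

\begin{proposition}\label{pr:return}
Let $\mathcal B$ be a closed ball of admissible points and let $\delta>0$. There is a $C^2$-neighbourhood of the container with the following property. For each container in it and each sufficiently small $\eps$, the gas has a smooth symplectic return map, on an energy level, which is defined on $\mathcal B$ and is $\delta$-close to $P$ in $C^4(\mathcal B)$.
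\end{proposition}

\Proof
For a nearby table, $\hat R=\Gamma R\Gamma^{-1}$ is close to $\rho(\alpha)$. It is therefore conjugate, by a matrix close to the identity, to a rotation by an angle close to $\alpha$. As $\alpha/\pi$ is irrational, for each tolerance there are a number $J$ and a neighbourhood of the container such that, among any $J$ consecutive powers of $\hat R$, one is within the tolerance of any prescribed rotation. So we can choose the integers in Proposition~\ref{pr:train} with $\hat R^{k}$ close to $\rho(\psi)$ and every $\hat R^{k_c}$ close to the identity.

We follow the gas for the time $T$. Since $\zeta_{j+N}=\hat R^{-1}\zeta_j$, we have
$$\Phi(Z_n)\Gamma^{-1}(\zeta_{n+1}-\zeta_n)=\Phi(X_n)\Gamma^{-1}\hat R^{\,k_c+mk-e}\,\hat\delta_b\zeta,$$
where $\hat\delta_b$ is $\delta_b$ with $\hat R$ in place of $\rho(\alpha)$. By Lemma~\ref{le:limit}, the $n$-th collision is then close to $\varphi^1_{h_n}$. The flights are close to the flow of $\frac12\sum_{i=0}^{N-1}\eta_i^2$, for the times that appear in (\ref{eq:Pi}). By (\ref{eq:period}), returning to the initial coordinates multiplies each $\zeta_j$ by $\hat R^{\,kM+1-\nu/N}$, which is close to $\rho(\Theta)$. The number of these maps does not depend on $\eps$.

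There are no other collisions. Indeed, by admissibility the gap between the discs $n$ and $n+1$ differs from its value on the train orbit by less than $\eps+o(\eps)$. So it still exceeds $3\eps$ when $|t-t_n|\ge4/p$, and in the remaining interval the two discs fly freely along one side and collide once.

The energy differs from that of the train orbit by $(\eps^2\Lambda/\sigma)\big(\sum_{i\ge0}\eta_i+O(\eps)\big)$. On the energy level of the train orbit we take the section $\xi_0=0$. There $(s_c,\eta_c,\zeta)$ are canonical coordinates and $\eta_0=-\sum_c\eta_c+O(\eps)$. After the time $T$, the section is reached by flowing for a time $O(\eps)$. Up to $O(\eps)$, this subtracts $\xi_0$ from every $\xi_i$ and changes nothing else. Finally, when $\sum_{i\ge0}\eta_i=0$ the flights give $\dot s_c=\eta_c-\eta_0=\partial K/\partial\eta_c$. So the return map is as close to $P$ as we wish.
\qed

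\section{Existence of elliptic islands}

A fixed point of a smooth symplectic map is \emph{non-degenerate elliptic} if two conditions hold. First, its eigenvalues are $e^{\pm i\omega_j}$, with $\sum l_j\omega_j\notin2\pi\Z$ for all integers with $0<\sum|l_j|\le4$. Second, in the Birkhoff normal form
\begin{equation}\label{eq:bnf}
v_j\mapsto e^{i\omega_j}v_j\Big(1+i\sum_l\mathcal T_{jl}|v_l|^2\Big)+O(|v|^4),\qquad v_j\in\mathbb C,
\end{equation}
the matrix $\mathcal T$ is invertible. Such a point persists under $C^4$-small symplectic perturbations. We use the following classical result.

\smallskip\noindent{\bf KAM Theorem} (\cite[Appendix 8]{arn}, \cite{pos,dou}). {\em Every neighbourhood of a non-degenerate elliptic fixed point of a $C^\infty$ symplectic map contains a set of positive measure made of invariant Lagrangian tori with quasi-periodic motion.}

\smallskip
We call this set an \emph{elliptic island}. Proposition~\ref{pr:return} gives at once:

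\begin{corollary}\label{co:criterion}
Suppose that $P$ has an admissible non-degenerate elliptic fixed point. Then, in every container of a $C^2$-neighbourhood and for all sufficiently small $\eps$, the gas has a non-degenerate elliptic periodic orbit.
\end{corollary}

The polygons that we can produce by $C^\infty$-small perturbations have $\alpha$ very close to $0$, so we study $P$ in this limit. Write $\zeta_j=\bar\zeta+\varrho_j$ with $\sum\varrho_j=0$, and put
$$\chi=(\rho(-\alpha)-\mathrm{Id})\,\bar\zeta,\qquad z=(s,\eta,\varrho).$$
The variables $z$ and $\chi$ Poisson commute, and
\begin{equation}\label{eq:lambda}
\{\chi^1,\chi^2\}=\lambda:=(2-2\cos\alpha)/N .
\end{equation}
We have $\delta_b\zeta=\varrho_{b+1}-\varrho_b$ for $b<N$, and $\delta_N\zeta=\rho(-\alpha)\varrho_1-\varrho_N+\chi$. We denote by $\delta_b^0$ these expressions at $\alpha=0$.

Under a Hamiltonian $H(z,\chi)$, the vector $\chi$ moves to $\chi+\lambda\Delta$, where $\dot\Delta=\nabla^\perp H:=(\partial H/\partial\chi^2,-\partial H/\partial\chi^1)$. At $\lambda=0$ we obtain the \emph{frozen flow} of $H$ on the space of triples $(z,\chi,\Delta)$. In it $\chi$ is constant, $z$ follows Hamilton's equations and $\dot\Delta=\nabla^\perp H$. This is again a Hamiltonian flow, with $\Delta$ playing the role of the momenta conjugate to $\chi$.

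We first choose the frozen flow that we want to imitate. Make a linear canonical change $(s,\eta)\to(\hat s,\hat\eta)$ such that $\hat s$ depends only on $s$ and $K=\frac12|\hat\eta|^2$. Let $(f_j,g_j)$, $1\le j\le N-1$, be linear canonical coordinates for $\varrho$. For positive constants $A_j,B_c,C$ put
$$H_0=K+\sum_j\Big(\frac{g_j^2}2+A_j\Big(\frac{f_j^4}4-\frac{f_j^2}2\Big)\Big)+f_1^2\sum_c\Big(\frac{B_c\hat s_c^2}2+C\hat s_c^4\Big).$$
The point $z_0$ with $\hat s=\hat\eta=0$, $f_j=1$, $g_j=0$ is an equilibrium.

\begin{lemma}\label{le:target}
The constants can be chosen so that $z_0$ is a non-degenerate elliptic fixed point of $\varphi^1_{H_0}$, and its frequencies together with $2\pi/5$ have no resonance of order at most $4$.
\end{lemma}

\Proof
The frequencies are $\sqrt{2A_j}$ and $\sqrt{B_c}$, so the resonances can be avoided. The subspace $\hat s=\hat\eta=0$ is invariant and carries uncoupled oscillators $\ddot x+2Ax=-3Ax^2-Ax^3$, with $x=f_j-1$ and $A=A_j$. At amplitude $a$ the frequency of such an oscillator is shifted by $(\frac38-\frac{15}8)Aa^2/\sqrt{2A}+o(a^2)$. So the corresponding block of $\mathcal T$ is diagonal and invertible. The constant $C$ enters $\mathcal T$ only by adding non-zero multiples of $C$ to the other $N-1$ diagonal entries. Hence $\det\mathcal T\neq0$ for large $C$.
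\qed

We fix these constants and a small closed ball $\mathcal B_0$ around $(z,\chi)=(z_0,0)$, and we put $H=H_0(z)+(\chi^1)^4$.

\begin{lemma}\label{le:weak}
There is $\delta_0>0$ with the following property. Let
$$(z,\chi)\mapsto\big(W(z,\chi),\ \rho(\Theta)(\chi+\lambda\Delta(z,\chi))\big)$$
be a smooth map, symplectic for the bracket (\ref{eq:lambda}), where $0<\lambda<\delta_0$ and $\Theta$ is $\delta_0$-close to $2\pi/5$ modulo $2\pi$. If $(W,\Delta)$ is $\delta_0$-close in $C^4(\mathcal B_0)$ to $(\varphi^1_{H_0}(z),\nabla^\perp(\chi^1)^4)$, then the map has a non-degenerate elliptic fixed point in $\mathcal B_0$.
\end{lemma}

\Proof
By Lemma~\ref{le:target} and the implicit function theorem, there is a fixed point near $(z_0,0)$. Its eigenvalues are simple, non-real and close to the unit circle, so they lie on it, the map being symplectic. They have no resonance of order at most $4$.

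Let $D$ denote the triple formed by $\Theta$ and the $3$-jets of $W$ and $\Delta$ at the fixed point. It is close to the triple $D_0$ of the limiting data. For all $(D,\lambda)$ near $(D_0,0)$, symplectic or not, we diagonalize the linear part and remove the quadratic terms and the cubic terms that are absent from (\ref{eq:bnf}). The remaining coefficients form a matrix $\mathcal T(D,\lambda)$ which depends smoothly on $(D,\lambda)$. For a symplectic map it equals the Birkhoff matrix up to invertible diagonal factors.

When $\lambda=0$, the coordinate $\chi^1+i\chi^2$ is simply multiplied by $e^{i\Theta}$, so the corresponding row of $\mathcal T$ vanishes. This row is therefore $\lambda$ times a smooth function, and $\lambda^{-1}\det\mathcal T$ is smooth near $(D_0,0)$.

At $D=D_0$ the map is the product of $\varphi^1_{H_0}$ and $\chi\mapsto\rho(2\pi/5)(\chi+\lambda\nabla^\perp(\chi^1)^4)$. The twist coefficient of the second factor is a non-zero multiple of $\lambda$, because $\cos^4$ has non-zero mean. So $\lambda^{-1}\det\mathcal T\ne0$ at $(D_0,0)$, and hence nearby.
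\qed

From now on we take
$$\psi=\frac{2\pi}{5N},\qquad M\equiv N\pmod{5N},\qquad \mu=M^{-2/3},$$
so that $M\psi\equiv2\pi/5$ modulo $2\pi$. Given real numbers $a_n$ and $\tau_n$, put
\begin{equation}\label{eq:h0}
\ell_n=(0,1)\,\rho(m\psi)\,\delta^0_b,\qquad h_n^0=-\tfrac12(\tau_n+\mu a_ns_c)^2\,\ell_n^2 .
\end{equation}
Let $P^0$ be the product (\ref{eq:Pi}) of frozen flows, with $h_n^0$ in place of $h_n$, followed by the rotation $\rho(2\pi/5)$ of every $\varrho_j$. The container will impose the $a_n$, but the $\tau_n$ will be at our disposal. The next lemma, proved in the appendix, says that this is enough.

\begin{lemma}\label{le:control}
Let $U\ge1$ and $\delta>0$. If $M$ is large enough, then for any $a_1,\dots,a_\nu\in[1/U,U]$ there are $\tau_1,\dots,\tau_\nu$, with $\tau_\nu=0$, such that $P^0$ is $\delta$-close in $C^4$ to the frozen map $\varphi^1_H$ on $\mathcal B_0\times\{\Delta=0\}$.
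\end{lemma}

\section{Containers with elliptic islands}

\subsection{Parabolic polygons}

We now build a polygon on which a periodic Jacobi field vanishes at all the marked points. The idea of turning an approximate orbit in Lazutkin coordinates into a true one, by a very small change of the boundary, was used by Kaloshin and Zhang \cite{kz} to create rational caustics. Changing the curvature at the vertices of a fixed orbit is a standard device; see \cite{dkp,vis}.

\begin{lemma}\label{le:polygon}
For each container $\Omega$ there is $U\ge1$ with the following property. For every $\nu\ge2$, every $C^\infty$-neighbourhood of $\Omega$ contains a container with a polygon such that:
\begin{enumerate}
\item the points $X_n=nL/\nu$ lie inside sides, and
$$\Phi(X_n)=\begin{pmatrix}1/a_n&0\\ *&a_n\end{pmatrix},\qquad a_n\in[1/U,U],\quad a_\nu=1;$$
\item the matrices $\Phi(X_1),\dots,\Phi(X_\nu)$ can be moved to any sufficiently close matrices of $SL_2(\R)$ by perturbations which keep the polygon and which tend to zero in $C^\infty$ with the size of the change.
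\end{enumerate}
\end{lemma}

\Proof
Let $r(\phi)$ be the radius of curvature as a function of the tangent angle, and let $U=2(\max r/\min r)^{1/3}$. The Lazutkin parameter is $\int r^{1/3}d\phi$, normalized to have period $1$.

Divide the boundary into $\nu$ arcs of equal length. Adding to $r$ a small function supported inside one arc and orthogonal to $1,\cos\phi,\sin\phi$ changes neither the length of that arc nor the other arcs. After such changes we may assume that $r^{-2/3}$ is not a combination of $1,\cos\phi,\sin\phi$ on any arc. So for each of the first $\nu-1$ arcs there is a function $r_n$ of this kind with $\int r^{-2/3}r_n\,d\phi\neq0$.

Consider the containers given by $r+\sum t_nr_n$, for small $t\in\R^{\nu-1}$. Let $\vartheta_n(t)$, $1\le n<\nu$, be the Lazutkin parameters of the division points, measured from the beginning of the first arc. The Lazutkin lengths of the first $\nu-1$ arcs vary independently and that of the last arc is fixed. Hence $t\mapsto(\vartheta_n(t))_n$ is a local diffeomorphism.

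For every $l$ there are smooth coordinates $(\vartheta,I)$ near the boundary of the phase cylinder in which the billiard map is
$$(\vartheta,I)\mapsto(\vartheta+I+O(I^l),\ I+O(I^l)).$$
Here $I$ is comparable to the angle with the tangent, and $\vartheta$ is the Lazutkin parameter when $I=0$ \cite{laz,mm,kz}. These coordinates are obtained from the radius of curvature by finitely many differentiations and quadratures, so they depend smoothly on $t$, with uniform error terms.

For large $q$, let $S_j(\vartheta)$ be the arc length of the boundary point of $(\vartheta+j/q,1/q)$. The points $S_j(0)$ are the vertices of an inscribed convex $q$-gon. Let $d_j$ be the length of the side from vertex $j$ to vertex $j+1$. Let $2\theta_j$ be the exterior angle and $\kappa_j$ the curvature at vertex $j$. Then $d_j$ and $\theta_j$ are of order $1/q$, and $d_j\kappa_j/(2\theta_j)\to1$ uniformly as $q\to\infty$.

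The points $S_j(\vartheta)$ satisfy the law of reflection up to an error which is $O(q^{-l})$ together with its derivative in $\vartheta$. Differentiating this law, we find that the numbers $y_j=-S_j'(0)\sin\theta_j$ satisfy
\begin{equation}\label{eq:jacobi}
\frac{y_{j-1}+y_j}{d_{j-1}}+\frac{y_j+y_{j+1}}{d_j}=\frac{2\kappa_j}{\sin\theta_j}\,y_j+O(q^{1-l}).
\end{equation}
So by changing the tangent and the curvature at each vertex by $O(q^{1-l})$, we can make the $q$-gon a true orbit and remove the error in (\ref{eq:jacobi}). With bump functions of width of order $1/q$, this change of the boundary is $O(q^{i-l})$ in $C^i$. It is therefore as small as required, once $l$ is fixed large enough and $q\to\infty$.

By (\ref{eq:optics}), the exact equation (\ref{eq:jacobi}) says that the function which goes affinely from $y_j$ to $-y_{j+1}$ along the side $j$ is a periodic Jacobi field. All the $y_j$ have the same sign, so the field has one zero inside each side. Its slope is $(1+o(1))\,d\phi/d\vartheta$, and $d\phi/d\vartheta$ is proportional to $r^{-1/3}$. Hence the ratio of any two slopes lies in $[1/U,U]$.

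Put $X=0$ at the zero on the side $0$, and let $Y_n(t)$ be the position of the zero on the side $\lfloor q\vartheta_n(0)\rfloor$. As $q\to\infty$, the continuous map $t\mapsto(Y_n(t)/L-n/\nu)_{n<\nu}$ converges uniformly. The $n$-th component of the limit is the normalized arc length from the point with Lazutkin parameter $\vartheta_n(t)$ to the point with parameter $\vartheta_n(0)$. So the limit has a non-degenerate zero at $t=0$. By degree theory there are parameters $t\to0$ for which $Y_n=nL/\nu$ exactly, for every $n$. The Jacobi field then vanishes at $0$ and at every $X_n$, which is item~1.

For item~2, choose three consecutive vertices between $X_{n-1}$ and $X_n$, where $X_0=0$. Varying the curvature at a vertex inserts a shear which fixes the line $y=0$ there. Three infinitesimal shears span $sl_2(\R)$ when their fixed lines, transported to one point, are distinct. This is so here. Indeed, the upper right entries of the transfer matrices between the three vertices are, up to sign,
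$$d_{j-1},\qquad d_j,\qquad d_{j-1}+d_j-\frac{2\kappa_j}{\sin\theta_j}\,d_{j-1}d_j=-(2+o(1))\,d_j .$$
By the inverse function theorem, each transfer matrix from $X_{n-1}$ to $X_n$ can be varied freely, independently of the others.
\qed

\subsection{Generic containers}

Let $N\ge2$, a container $\Omega$ and a $C^\infty$-neighbourhood of it be given. Take $U$ from Lemma~\ref{le:polygon}, $\delta_0$ from Lemma~\ref{le:weak}, and then $M$ from Lemma~\ref{le:control} with $\delta=\delta_0/2$. Lemma~\ref{le:polygon} gives a container in the neighbourhood, a polygon and numbers $a_n$. Lemma~\ref{le:control} then gives the $\tau_n$. We have
$$R=\Phi(X_\nu)=\begin{pmatrix}1&0\\\gamma&1\end{pmatrix},$$
and by item~2 of Lemma~\ref{le:polygon} we may assume that $\gamma\neq0$.

Everything chosen so far is now fixed. For small $\beta>0$ we put
$$\Gamma=\begin{pmatrix}1/\beta&0\\0&\beta\end{pmatrix},\qquad \alpha=\arcsin(\gamma\beta^2),\qquad p=1/\beta,\qquad \sigma=\mu\beta^{1/2},$$
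and we consider only those $\beta$ for which $\alpha/\pi$ is irrational. Using item~2 again, we replace $\Phi(X_n)$ by $\Phi(X_n)F(\tau_na_n\beta^{3/2})$ for $n<\nu$, and $R$ by
$$\Gamma^{-1}\rho(\alpha)\Gamma=\begin{pmatrix}\cos\alpha&-\gamma\beta^4\\ \gamma&\cos\alpha\end{pmatrix}.$$
These changes tend to zero with $\beta$, while the polygon is unchanged and $p\to\infty$. So for small $\beta$ the container is still in the given neighbourhood, and the data are as required in Section~2.

For the new matrices, and for $1\le n\le\nu$,
$$\sqrt p\,\big(1,\ \sigma s_c/p\big)\,\Phi(X_n)\Gamma^{-1}\longrightarrow\big(0,\ \tau_n+\mu a_ns_c\big)\qquad\text{as }\beta\to0 .$$
Also $\alpha\to0$ and $\lambda\to0$. So in the variables $(z,\chi)$ the polynomials $h_n$ of (\ref{eq:kick}) converge to the $h_n^0$ of (\ref{eq:h0}), and $\rho(\Theta)\to\rho(2\pi/5)$. Hence $P$ has the form considered in Lemma~\ref{le:weak}, and its $(W,\Delta)$ converges in $C^4(\mathcal B_0)$ to the corresponding components of $P^0(z,\chi,0)$.

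By Lemmas~\ref{le:control} and~\ref{le:weak}, $P$ has a non-degenerate elliptic fixed point for small $\beta$. This point is admissible, because $s$ stays bounded along its orbit while $\sigma\to0$. So Corollary~\ref{co:criterion} applies to containers arbitrarily $C^\infty$-close to $\Omega$.

The flow through the tori given by the KAM theorem sweeps out an invariant set of positive Liouville measure. On it all the discs stay near the polygon, so it does not have full measure in its component of the energy level. We have proved:

\begin{theorem}\label{th:1}
For every $N\ge2$ there is a set $\mathcal U_N$ of containers, open in the $C^2$ topology and dense in the $C^\infty$ topology, with the following property. For each $\Omega\in\mathcal U_N$ there is $\eps_0>0$ such that, for all $0<\eps<\eps_0$, the gas of $N$ hard discs of diameter $\eps$ in $\Omega$ has a non-degenerate elliptic periodic orbit on every positive energy level. In particular it has an elliptic island and is not ergodic.
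\end{theorem}

With the $C^\infty$ topology the containers form a Baire space. Intersecting the sets $\mathcal U_N$, we obtain:

\begin{theorem}\label{th:2}
There is a $C^\infty$-residual set of containers in each of which, for every $N\ge2$ and every sufficiently small diameter, the gas of $N$ hard discs is not ergodic.
\end{theorem}

\Remark
Since $\mathcal U_N$ is open, it contains real analytic containers arbitrarily close to any given one. The theorems do not decide the question for a prescribed container, such as an ellipse. The bound $\eps_0$ depends on $N$ and $\Omega$, and we give no lower bound for the measure of the islands.

\section{Appendix}

\subsection{Proof of Lemma~\ref{le:limit}}

Put $\tilde\xi=\sigma\xi$ and $\tilde\eta=\Lambda\eta/\sigma$. All the error terms below are estimated in $C^4$, with respect to the scaled variables, on compact sets.

\smallskip\noindent{\bf Flights.}
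Let the flight go from $X$ to $X'=X+vt$. The disc has speed $v+\eps^2\tilde\eta+O(\eps^3)$. Its line crosses the normal to the polygon at $X$ with $(y,u)=\eps^{3/2}((\tilde y,\tilde u)+O(\eps))$, and the disc is at distance $\eps\tilde\xi+O(\eps^2)$ beyond the crossing.

In the variables $\eps^{-3/2}(y,u)$, the map given by one lap is its linear part plus $O(\eps^{3/2})$. The linear part is conjugate to a rotation by a bounded matrix. So after $O(1/\eps)$ laps and a last incomplete one, the deviation from the linear map $\Phi(X')\Phi(X)^{-1}$ is $O(\eps^{1/2})$. This gives the claim for $\zeta$.

The length of a ray between two normals to the polygon has zero first variation. So each lap has length $L+O(\eps^3)$, and the whole path between the normals at $X$ and $X'$ has length $X'-X+O(\eps^2)$. In the time $t$ the disc covers $X'-X+\eps^2\tilde\eta t+O(\eps^2)$. Hence $\tilde\xi$ increases by $\eps\tilde\eta t+O(\eps)$, and $\tilde\eta$ changes by $O(\eps)$. Since $\eps\Lambda T/\sigma^2\to1$, this gives the claim for $\xi$ and $\eta$. The same estimates hold at intermediate times.

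\smallskip\noindent{\bf Collisions.}
Measure time from $t_n$, and put
$$p'=w/\eps,\qquad Y=\tilde y_{n+1}-\tilde y_n,\qquad V=\tilde u_{n+1}-\tilde u_n .$$
The vector from the rear centre to the front centre, divided by $\eps$, is
$$\Big(1+\tilde\xi_c-\tilde\xi_0-\big(p'+\eps(\tilde\eta_0-\tilde\eta_c)\big)t,\ \ \eps^{1/2}(Y+tV)\Big).$$
It first has length $1$ at a time $t_*+O(\eps)$, where $t_*=(\tilde\xi_c-\tilde\xi_0)/p'$. At that time it equals $\mathbf n=(\sqrt{1-\eps y_*^2},\ \eps^{1/2}y_*)$, with $y_*=Y+t_*V+O(\eps)$. The component along $\mathbf n$ of the velocity of approach is
$$j=w+\eps^2\big(\tilde\eta_0-\tilde\eta_c-\tfrac12p'y_*^2-Vy_*\big)+O(\eps^3).$$
The front disc receives the impulse $j\mathbf n$, and the rear disc receives $-j\mathbf n$. We extrapolate back to $t=0$ and hand over the longitudinal variables. Up to $O(\eps)$, the variables $\tilde\xi_0$ and $\tilde\xi_c$ are unchanged, and the other increments are
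$$\tilde\eta_c:\ \ p'y_*^2+Vy_*,\qquad \tilde u_{n+1}:\ \ p'y_*,\qquad \tilde y_{n+1}:\ \ -t_*p'y_*,$$
with the opposite increments for $\tilde\eta_0$, $\tilde u_n$ and $\tilde y_n$.

This is the time-one map of $-\frac12p'(Y+t_*V)^2$. Indeed, along that flow $t_*$ and $y_*=Y+t_*V$ are constant, $\dot V=2p'y_*$ and $\dot{\tilde\eta}_c=y_*V$. Passing to the variables $(\xi,\eta,\zeta)$ divides the Hamiltonian by $\Lambda$. Since $p'\to p$ and $\Phi(Z_n+\eps)=\Phi(Z_n)+O(\eps)$, item~2 follows.
\qed

\subsection{Proof of Lemma~\ref{le:control}}

All flows in this proof are frozen flows, and limits are taken with all derivatives on compact sets. We use the product formulas, which express the flows of $V+V'$ and $\{V,V'\}$ as limits of products of the flows of $V$ and $V'$. Arguments of this kind are classical in control theory \cite{jur}.

We call an index $n$ a \emph{slot}. Let $E_b$ be the plane of linear forms spanned by the two components of $\delta_b^0$. The Poisson bracket is non-degenerate on $E_b$. Each pair $(b,c)$ occurs exactly once in any $N(N-1)$ consecutive slots, and from one occurrence to the next $m\psi$ increases by $2\pi/5$. So the forms $\ell_n$ at two successive occurrences are a basis $\ell_{bc},\ell'_{bc}$ of $E_b$, and each of them recurs with period $5N(N-1)$.

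A \emph{word} is a finite product of maps
$$\varphi_K^t\quad(t\ge0),\qquad \varphi^t_{\ell^2},\quad \varphi^t_{s_c\ell^2}\quad(t\in\R),\qquad \ell\in\{\ell_{bc},\ell'_{bc}\},$$
where $b$ and $c$ may vary from factor to factor. Its \emph{duration} is the sum of the times in its factors $\varphi_K^t$.

\smallskip\noindent{\bf Step 1.} {\em Let $V$ be polynomial in $s$, a quadratic form in $(\varrho,\chi)$, and independent of $\eta$. Then $\varphi_V^t$ is a limit of words of duration zero, for every $t$.}

The functions $V$ with this property form a Lie algebra $\mathcal W$. For linear forms we have $\{\ell^2,\ell'^2\}=4\{\ell,\ell'\}\ell\ell'$. Hence $\mathcal W$ contains the space $S^2E_b$ of quadratic forms built on $E_b$, which is a copy of $sl_2(\R)$.

Suppose that $S^2E\subset\mathcal W$ and that $E_b$ is not orthogonal to $E$. The pairs $(\ell,\ell')\in E\times E_b$ with $\{\ell,\ell'\}\ne0$ are dense, so the same identity gives $S^2(E+E_b)\subset\mathcal W$. This applies to $E=E_1+\dots+E_{b-1}$ for $b=2,\dots,N$ in turn. Indeed, for $b<N$ the plane $E_b$ is not orthogonal to $E_{b-1}$. For $b=N$, the space $E$ consists of all linear forms in $\varrho$, and $\delta_N^0$ involves $\varrho$.

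The $E_b$ together span all linear forms in $(\varrho,\chi)$. So the algebras $S^2E_b$ generate the algebra $\mathcal Q$ of all quadratic forms in $(\varrho,\chi)$, and in particular $\{\mathcal Q,\mathcal Q\}=\mathcal Q$. The set of $Q\in\mathcal Q$ with $s_cQ\in\mathcal W$ is an ideal. It meets each simple algebra $S^2E_b$ non-trivially, so it is all of $\mathcal Q$. Taking brackets, we get every monomial in $s$ times every element of $\mathcal Q$.

\smallskip\noindent{\bf Step 2.} {\em The map $\varphi_H^1$, followed by the rotation $\rho(-2\pi/5)$ of every $\varrho_j$, is a limit of words of duration one.}

For $Q\in\mathcal Q$, the flow of $\hat s_1Q$ preserves $Q$ and translates $\hat\eta_1$ by a multiple of $Q$. Its maps at times $\pm1$ therefore conjugate $\varphi^t_K$ to the flows of $K\pm\hat\eta_1Q+\frac12Q^2$. Take $Q_j=\sqrt{NA_j/2}\,f_j^2$ for $j<N$ and $Q_N=\sqrt{2N}\,(\chi^1)^2$. Then
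$$H=V+\frac1{2N}\sum_{j=1}^N\sum_\pm\Big(K\pm\hat\eta_1Q_j+\tfrac12Q_j^2\Big),$$
with $V$ as in Step~1. The product formula gives the claim for $\varphi_H^1$. The rotation is part of the flow of $\frac12|\varrho|^2\in\mathcal Q$, so it is covered by Step~1.

\smallskip\noindent{\bf Step 3.} {\em Given a word of duration one, the $\tau_n$ can be chosen so that the product (\ref{eq:Pi}) built with the $h_n^0$ converges to it as $M\to\infty$, uniformly in the $a_n$.}

The function $h_n^0$ is the sum of three commuting terms,
\begin{equation}\label{eq:three}
h_n^0=-\tfrac12\tau_n^2\ell_n^2-\mu\tau_na_ns_c\ell_n^2-\tfrac12\mu^2a_n^2s_c^2\ell_n^2 .
\end{equation}
We assign to the factors of the word consecutive blocks of slots, and we put $\tau_n=0$ in every slot not mentioned below. For the moment we ignore the third term of (\ref{eq:three}).

Let $\ell,\ell'$ be the forms $\ell_{bc},\ell'_{bc}$, in either order. The time-one maps of $-\frac12\tau^2\ell^2$ and $-\frac12\tau'^2\ell'^2$ act on the same symplectic plane, and their product has trace $2-(\tau\tau'\{\ell,\ell'\})^2$ there. If $|\tau\tau'\{\ell,\ell'\}|=1$, the product has order six. So, for any $\tau\neq0$, twelve alternating maps of this kind, beginning with the first, give the identity. We call them a \emph{cycle}. A cycle fits into a bounded number of slots, and the signs of its twelve numbers $\tau_n$ are free.

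A factor $\varphi^t_{\ell^2}$ with $t<0$ is given by one slot with $\tau_n^2=-2t$. For $t>0$ it is given by the last eleven maps of a cycle with $\tau^2=2t$. In both cases the second term of (\ref{eq:three}) contributes $O(\mu)$.

For a factor $\varphi^t_{s_c\ell^2}$ we repeat a cycle with $\tau^2=1$. Up to $O(\mu^2)$, the $r$-th repetition is the time-one map of
$$\mu\sum_{i=1}^{12}\epsilon_{i,r}\,a_{i,r}V_i .$$
Here the $V_i$ are fixed functions with $V_1=-s_c\ell^2$, the $a_{i,r}\in[1/U,U]$ are the numbers $a_n$ of the slots used, and the signs $\epsilon_{i,r}$ are free. We take $\epsilon_{1,r}=-\operatorname{sign}t$ and stop when $\mu\sum_ra_{1,r}$ reaches $|t|$, which takes $O(1/\mu)$ repetitions. For $i\ge2$ we choose each sign opposite to the current value of $\sum_r\epsilon_{i,r}a_{i,r}$, so that these sums remain in $[-U,U]$. By summation by parts, the product of the repetitions is $\varphi^t_{s_c\ell^2}+O(\mu)$.

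The blocks described so far occupy $O(1/\mu)=o(\nu)$ slots. The remaining slots, except the last, are divided among the factors $\varphi_K^t$ in proportion to their times. In the last slot we put $\tau_\nu=0$.

We have neglected the flow of $K$ inside the blocks of the other factors, whose total time is $O(1/(\mu\nu))=O(M^{-1/3})$. We have also neglected the third terms of (\ref{eq:three}), whose total size is $O(\nu\mu^2)=O(M^{-1/3})$. The partial products that we kept, and their inverses, are bounded with their derivatives on compact sets, uniformly in $M$. By Gronwall's inequality, restoring the neglected flows changes the result by $o(1)$.

This proves Step~3, and the lemma follows from Steps~2 and~3.
\qed

\end{document}
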